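\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
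\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Hilb}{\on{Hilb}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\HC}{\on{HC}}
\newcommand{\ev}{\on{ev}}
\newcommand{\cyc}{\mathrm{cyc}}

\begin{document}

\title[The derived Harish-Chandra isomorphism over the integers]
{The derived Harish-Chandra isomorphism for $GL_n$\\ over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We compute the algebra of functions on the derived stack of pairs of commuting $n\times n$ matrices
over an arbitrary commutative ring. Over $\BZ$, restriction to diagonal matrices identifies its homology with
an algebra of $S_n$-invariants, as conjectured in characteristic zero by Berest, Felder, Patotski, Ramadoss and
Willwacher. Their formula therefore holds in every odd characteristic, including those that divide $n!$;
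in characteristic $2$ we find the exact correction. The same goes for the stack of $GL_n$-local systems on a torus.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The purpose of this paper is to determine, with integral coefficients, the coherent cohomology of
two derived stacks:

\medskip

\noindent--The stack of pairs of commuting $n\times n$ matrices up to conjugation;

\medskip

\noindent--The stack of $GL_n$-local systems on the two-dimensional torus.

\medskip

Over the complex numbers, the second algebra has been computed by means of Langlands duality.
We will give a direct argument, which treats all primes at once.

\ssec{The problem}

\sssec{}

Fix $n\geq 1$, and set $V=\BZ^n$, $G=GL(V)$, $\fg=\End(V)$. Let $X=(x_{ab})$ and $Y=(y_{ab})$ be two generic
matrices. The \emph{derived commuting scheme} is the spectrum of the Koszul complex
$$K:=\BZ[x_{ab},y_{ab}]\otimes \Lambda[\theta_{ab}]=\BZ[\fg\times \fg]\otimes \Lambda^\bullet(\fg^*),
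\qquad d\theta_{ab}=(XY-YX)_{ab},$$
where the $\theta_{ab}$ have homological degree $1$.

\medskip

For a commutative ring $k$, the algebra of functions on its stack quotient by $G_k$ is
$$R_k:=\RG(G_k,K_k).$$
If $k$ is a field of characteristic $0$, this is just the subcomplex of invariants in $K_k$.

\sssec{}

Consider the graded algebra
$$B:=\BZ[x_1,y_1,\dots,x_n,y_n]\otimes \Lambda[\theta_1,\dots,\theta_n],$$
on which $S_n$ acts by permuting the triples $(x_i,y_i,\theta_i)$.
Setting all off-diagonal variables equal to zero defines a map of DG algebras $K\to B$, where $B$ has zero differential.
We obtain the \emph{derived Harish-Chandra homomorphism}
$$\HC_k:H_\bullet(R_k)\to H_\bullet(K_k)^{G_k}\to (B_k)^{S_n}.$$

The problem is to compute $R_k$, and to decide for which $k$ the map $\HC_k$ is an isomorphism.

\sssec{}

For $k$ a field of characteristic $0$, the bijectivity of $\HC_k$ was conjectured in \cite{BFPRW}. That paper proves it for $n=2$
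and in the limit $n\to\infty$, and proves surjectivity for all $n$. The version for commuting pairs in a group was
conjectured in \cite{BRY}. It was established for complex reductive groups by Li, Nadler and Yun \cite{LNY}, who
take as an input a universal variant of Bezrukavnikov's description of the affine Hecke category.

\medskip

The underived counterpart of the problem is the Chevalley restriction theorem for the commuting scheme. For $\mathfrak{gl}_n$
in characteristic $0$ see \cite{GG,Va,Do}, and for large characteristic see \cite{Xi}. For the normality and the Cohen--Macaulay
property of the commuting scheme itself, see \cite{SY} and \cite{SXY}. We will not use any of these results.

\medskip

We know of no earlier computation of $R_k$ for $k=\BZ$, or in characteristic $p\leq n$. For such $k$,
neither $G$-invariants nor $S_n$-invariants are exact. A priori, $R_\BZ$ could have torsion, and
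its homology modulo $p$ could contain classes that vanish on diagonal matrices.

\ssec{What is proved here?}

\sssec{}

For a free $k$-module $A$, let $\Gamma^m(A)\subset A^{\otimes m}$ be the module of symmetric tensors. Our main result reads:

\begin{thm} \label{t:main} \hfill

\smallskip

\noindent{\em(a)} The map $\HC_\BZ:H_\bullet(R_\BZ)\to B^{S_n}$ is an isomorphism of graded rings.

\smallskip

\noindent{\em(b)} For every commutative ring $k$, the $E_\infty$-algebra $R_k$ is equivalent to $B^{S_n}\otimes k$ with zero differential. In particular,
$$H_j(R_k)\simeq \Gamma^{n-j}(k[x,y])\otimes_k \Lambda^j(k[x,y]) \quad \text{for } 0\leq j\leq n,$$
and $H_j(R_k)=0$ for all other $j\in \BZ$.

\smallskip

\noindent{\em(c)} The map $\HC_k$ is injective for every $k$. For $n\geq 2$, it is surjective if and only if
$k$ has no non-zero $2$-torsion.
\end{thm}

The smallest instance of the exception in (c) is $n=2$, $k=\BF_2$: the element $\theta_1\theta_2$ is $S_2$-invariant,
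but is not in the image.

\sssec{}

Let $\on{LocSys}_{G}(T^2)$ be the derived stack of $G$-local systems on the torus, i.e., the quotient by $G$ of the derived
fiber over $1$ of the commutator map $G\times G\to G$. By localization we will obtain:

\begin{cor} \label{c:torus}
For every commutative ring $k$ there is an equivalence of $E_\infty$-algebras
$$\RG(\on{LocSys}_{G}(T^2)_k,\CO)\simeq
\left(\BZ[x_1^{\pm 1},y_1^{\pm 1},\dots,x_n^{\pm 1},y_n^{\pm 1}]\otimes \Lambda[\theta_1,\dots,\theta_n]\right)^{S_n}\otimes k.$$
\end{cor}

For $k=\mathbb{C}$ this is the $GL_n$ case of the formula of \cite{LNY}.

\sssec{}

The method also allows non-trivial coefficients. Let $\Hilb$ be the Hilbert scheme of $n$ points on $\BA^2$, and let $\CV$ be its
tautological bundle of rank $n$. A representation $W$ of $G$ gives rise to a vector bundle $\CW$ on $\Hilb$, associated with the frame bundle of $\CV$.

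\begin{thm} \label{t:coeff}
Let $k$ be an algebraically closed field of any characteristic. Let $W$ be a finite-dimensional polynomial representation of $G_k$,
homogeneous of degree $e$, that has a good filtration. Then:

\smallskip

\noindent{\em(a)} $H^i(\Hilb_k,\CW)=0$ for $i>0$.

\smallskip

\noindent{\em(b)} For every $j\in \BZ$ there is a canonical isomorphism
$$H_j\left(\RG(G_k,K_k\otimes \Sym^e(V_k^*)\otimes W)\right)\simeq H^0(\Hilb_k,\Lambda^j\CV\otimes \CW).$$
\end{thm}

In characteristic $0$, point (a) is part of Haiman's vanishing theorem \cite{Ha}, and the cohomology of $\Lambda^j\CV$ was
computed by Scala \cite{Sc}. Our argument relies on neither.

\begin{rem}
The scope of these results is limited in two ways. The proof is specific to $GL_n$ and to \emph{pairs} of matrices. Further,
we compute the derived invariants of the complex $K_k$; we make no claim about the individual groups $H^i(G_k,H_j(K_k))$.
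\end{rem}

\ssec{The ingredients of the proof}

\sssec{}

The first ingredient is the description of functions on a stack of representations by a resolution, whose terms are
invariant functions on representations of \emph{free} objects. In characteristic $0$ this is the presentation by excursion operators of
\cite[Sect. 2.4]{GKRV}. Its combination with good filtrations in positive characteristic is due to Fargues and Scholze \cite[Sect. VIII.5]{FS}.
It shows that our complexes have no cohomology in positive degrees.

\sssec{}

The second ingredient is to add a vector $v\in V$ to the pair of matrices, in the spirit of \cite{GG}, and to discard the locus where $v$ is
not cyclic. We show that this does not change the cohomology. The technique is the estimate of weights in local cohomology
that goes back to Van den Bergh \cite{VdB} and Teleman \cite{Te}; see also \cite{HL}. Since we need it in all characteristics,
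we supply a proof.

\sssec{}

The third ingredient is that on the cyclic locus the Koszul complex splits into the direct sum of the bundles $\Lambda^j\CV[j]$.
The bound furnished by the first ingredient then passes to each summand, and forces their higher cohomology to vanish.
What remains is a computation of global sections.

\ssec{Organization of the paper}

Sects. \ref{s:free}, \ref{s:cyc} and \ref{s:Hilb} treat the three ingredients in turn; the last of them ends with the proof of Theorem \ref{t:coeff}.
In Sect. \ref{s:HC} we identify the map $\HC_k$ in terms of the Hilbert scheme, and prove Theorem \ref{t:main} and Corollary \ref{c:torus}.

\ssec{Notation and conventions}

\sssec{}

A subscript $k$ denotes base change from $\BZ$. From Sect. \ref{s:free} through Sect. \ref{s:Hilb}, and in Sect. \ref{ss:field},
we work over an algebraically closed field $k$ and omit this subscript.

\medskip

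We write $H_j=H^{-j}$, and set $\Lambda^j=0$ for $j<0$.

\sssec{}

Representations of group schemes are algebraic, and $\RG(G,-)$ is computed by the Hochschild complex \cite[I.4]{Ja}.
In particular, $R_\BZ$ is a complex of torsion-free abelian groups and $R_k=R_\BZ\otimes k$.

\medskip

For a $G$-scheme $Z$, we denote by $\RG(Z/G,-)$ the quasi-coherent cohomology of the quotient stack.

\medskip

A representation of $G$ is \emph{polynomial} if the action extends to the monoid $\End(V)$. All we will use is that its
weights have non-negative coordinates.

\section{Resolution by free algebras} \label{s:free}

In this section we bound our complexes from above. To do so, we replace the Koszul complex by a complex whose terms have no higher cohomology.

\ssec{Digression: good filtrations}

\sssec{}

A finite-dimensional $G$-module \emph{has a good filtration} if it is a successive extension of modules induced from characters of
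a Borel subgroup. We will use the following standard facts:

\begin{thm} \label{t:good} \hfill

\smallskip

\noindent{\em(a)} If $M$ has a good filtration, then $H^i(G,M)=0$ for $i>0$.

\smallskip

\noindent{\em(b)} If $M_1$ and $M_2$ have good filtrations, then so does $M_1\otimes M_2$.

\smallskip

\noindent{\em(c)} The modules $\Lambda^j(V)$, $\Sym^a(V^*)$ and $\Sym^a(\fg^*)$ have good filtrations.
\end{thm}

Point (a) follows from \cite[II.4.13]{Ja}. Point (b) is the theorem of Wang, Donkin and Mathieu, see \cite[II.4.21]{Ja}.
In (c), the first two modules are themselves induced. For the third, one combines (b) with the Cauchy filtration of
$\Sym^a(V\otimes V^*)$, whose subquotients are tensor products of a Schur module of $V$ and a Schur module of $V^*$, see \cite[Sect. III.1]{ABW}.

\ssec{Connectivity}

\sssec{}

We claim:

\begin{prop} \label{p:conn}
If $W$ has a good filtration, then
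$$H^i\left(\RG(G,K\otimes k[V]\otimes W)\right)=0 \quad \text{for } i>0.$$
\end{prop}

\begin{proof}
Let $S=k[\fg]$, graded so that linear forms have degree $2$, and let $S_+$ be its augmentation ideal. The commutator defines a $G$-equivariant
homomorphism of graded algebras $S\to k[\fg\times \fg]$. The complex $K$ is the base change along this map of the Koszul resolution of
the $S$-module $k$.

\medskip

A second equivariant free resolution of $k$ is the normalized bar resolution, with terms $S\otimes S_+^{\otimes s}$. The tensor
product over $S$ of the two resolutions maps quasi-isomorphically to each of them. All three are bounded above complexes of
free $S$-modules, so these maps remain quasi-isomorphisms after base change. Hence, $K$ is $G$-equivariantly quasi-isomorphic to a
graded complex $C$ with terms
$$C^{-s}=k[\fg\times \fg]\otimes S_+^{\otimes s}, \quad s\geq 0.$$

In each degree, all the complexes involved are bounded and finite-dimensional, and $\RG(G,-)$ commutes with direct sums.
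We can therefore fix a degree, and replace $k[V]$ by $\Sym^e(V^*)$. By Theorem \ref{t:good}(b,c), the terms of the resulting
summand of $C\otimes \Sym^e(V^*)\otimes W$ have good filtrations. By Theorem \ref{t:good}(a), its derived invariants are the termwise
invariants, and these live in degrees $\leq 0$.
\end{proof}

\begin{rem}
Before normalization, the $s$-th term of $C$ is $k[\fg^{s+2}]$, the algebra of functions on representations of the free
algebra on $s+2$ generators.
\end{rem}

\section{Adding a cyclic vector} \label{s:cyc}

In this section we show that the cohomology in Proposition \ref{p:conn} can be computed on the locus where the vector is cyclic, provided
that $W$ is polynomial. The argument takes place on a vector space: the matrices are \emph{not} assumed to commute.

\ssec{The statement}

\sssec{}

Set
$$\CX:=\fg\times \fg\times V.$$
Let $\CX^\cyc\subset \CX$ be the open subset of triples $(X,Y,v)$ such that the vectors $w(X,Y)v$ span $V$, where $w$ runs over all words in two letters.

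\medskip

For $1\leq m\leq n$, write $V=V'\oplus V''$, where $V'$ is spanned by the first $n-m$ basis vectors and $V''$ by the remaining $m$.
Let $\lambda_m:\BG_{\mathrm m}\to G$ act with weight $0$ on $V'$ and with weight $1$ on $V''$.

\begin{thm} \label{t:cyc}
Let $E$ be a finite-dimensional $G$-module. Assume that for every $1\leq m\leq n$, the weights of $\lambda_m$ on $E$ are $\geq -m(n-m)$.
Then the restriction map
$$\RG(G,k[\CX]\otimes E)\to \RG(\CX^\cyc/G,\CO\otimes E)$$
is an isomorphism.
\end{thm}

The proof is given in Sect. \ref{ss:proof cyc}.

\sssec{}

Let $K_\CX=\CO_\CX\otimes \Lambda^\bullet(\fg^*)$ be the complex of sheaves on $\CX$ corresponding to $K\otimes k[V]$.

\begin{cor} \label{c:cyc}
For a finite-dimensional polynomial representation $W$, the map
$$\RG(G,K\otimes k[V]\otimes W)\to \RG(\CX^\cyc/G,K_\CX\otimes W)$$
is an isomorphism.
\end{cor}

\begin{proof}
The weights of $\lambda_m$ on $\fg^*$ belong to $\{-1,0,1\}$, and $-1$ occurs with multiplicity $m(n-m)$. Its weights on $W$ are non-negative.
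So Theorem \ref{t:cyc} applies to $E=\Lambda^j(\fg^*)\otimes W$ for every $j$, i.e., to each of the finitely many terms of the complex.
\end{proof}

\ssec{The stratification}

\sssec{}

Let $\CQ$ be the quotient of $\CO_\CX\otimes V$ by the subsheaf generated by the sections $w(X,Y)v$. Let $\CX_{\leq m}\subset \CX$
be the open subset where the fibers of $\CQ$ have dimension $\leq m$, so that
$$\CX^\cyc=\CX_{\leq 0}\subset \CX_{\leq 1}\subset \dots\subset \CX_{\leq n}=\CX.$$

Fix $m\geq 1$. Let $\CX_m\subset \CX_{\leq m}$ be the Fitting stratum of $\CQ$ of rank $m$. This is the closed subscheme that
classifies maps to $\CX$ along which $\CQ$ pulls back to a locally free sheaf of rank $m$. Its complement is $\CX_{\leq m-1}$.

\sssec{} \label{sss:stratum}

The quotient $\CO\otimes V\to \CQ$ defines a $G$-equivariant map from $\CX_m$ to the Grassmannian $G/P$, where $P$ is the
stabilizer of $V'$. Let $\fp=\on{Lie}(P)$. The scheme-theoretic fiber over the base point is the open subscheme
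$$\CY_m\subset \fp\times \fp\times V'$$
of triples for which $v$ generates $V'$. Thus,
$$\CX_m\simeq G\times^P \CY_m, \qquad \CX_m/G\simeq \CY_m/P.$$

We have
\begin{equation} \label{e:quot}
\CX/(\fp\times \fp\times V')\simeq \Hom(V',V'')^{\oplus 2}\oplus V'',
\end{equation}
and $\dim(G/P)=m(n-m)$. Hence, $\CX_m$ is smooth of codimension
$$c=m(n-m)+m.$$

Let $N$ be its normal bundle. Then $N|_{\CY_m}$ is a $P$-equivariant quotient of the trivial bundle with fiber \eqref{e:quot}.
Note that $\lambda_m$ acts on this fiber with weight $1$.

\sssec{}

Let $\CY_m^0\subset \CY_m$ be the fixed locus of $\lambda_m$; it consists of the triples with $X$ and $Y$ block-diagonal. Whether $v$
generates $V'$ depends only on $X|_{V'}$ and $Y|_{V'}$. Therefore,
\begin{equation} \label{e:product}
\CY_m=\CY_m^0\times \Hom(V'',V')^{\oplus 2},
\end{equation}
where $\lambda_m$ acts on the second factor with weight $-1$.

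\begin{lem} \label{l:weights}
Let $\CF$ be a $P$-equivariant vector bundle on $\CY_m$, such that $\lambda_m$ acts on $\CF|_{\CY^0_m}$ with strictly positive weights.
Then $\RG(\CY_m/P,\CF)=0$.
\end{lem}

\begin{proof}
Let $\CM$ be the direct image of $\CF$ along the affine projection $\CY_m\to \CY_m^0$. By \eqref{e:product}, it is a locally finitely generated graded module over a
polynomial algebra over $\CO_{\CY^0_m}$, whose generators have weight $1$. Its quotient by these generators is $\CF|_{\CY_m^0}$.
By the graded Nakayama lemma, $\CM$ has strictly positive weights. Hence, so do the $P$-modules $H^i(\CY_m,\CF)=H^i(\CY^0_m,\CM)$.

\medskip

It remains to show that $H^\bullet(P,M)=0$ for any $P$-module $M$ on which $\lambda_m$ has strictly positive weights.
Let $U_P\simeq \Hom(V'',V')$ be the unipotent radical of $P$. The weights of $k[U_P]$ are non-negative, so the terms $M\otimes k[U_P]^{\otimes s}$
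of the Hochschild complex have strictly positive weights. Consequently,
$$H^\bullet(U_P\rtimes \lambda_m(\BG_{\mathrm m}),M)=H^\bullet(U_P,M)^{\BG_{\mathrm m}}=0.$$
The subgroup $U_P\rtimes \lambda_m(\BG_{\mathrm m})$ is normal in $P$, because $\lambda_m$ is central in the Levi subgroup. We conclude by the
Lyndon--Hochschild--Serre spectral sequence \cite[I.6.6]{Ja}.
\end{proof}

\ssec{Proof of Theorem \ref{t:cyc}} \label{ss:proof cyc}

\sssec{}

It suffices to show that for every $m\geq 1$, the cohomology of $\CO\otimes E$ on $\CX_{\leq m}/G$ with supports in $\CX_m/G$ vanishes.

\medskip

Since $\CX_m$ is smooth of codimension $c$, the sheaves of local cohomology $\CH^i_{\CX_m}(\CO)$ vanish for $i\neq c$. The sheaf
$\CH^c_{\CX_m}(\CO)$ has an exhaustive increasing $G$-equivariant filtration by the annihilators of the powers of the ideal of $\CX_m$.
Its subquotients are
$$(\Sym^a N^*)^*\otimes \det(N), \quad a\geq 0.$$

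Cohomology commutes with filtered colimits. So, by Sect. \ref{sss:stratum}, we have to prove that
$$\RG\left(\CY_m/P,\,(\Sym^a N^*)^*\otimes \det(N)\otimes E\right)=0.$$

\sssec{}

Over $\CY_m^0$, the bundle $N$ has rank $c$ and is pure of weight $1$. Hence, the weights of the above bundle over $\CY^0_m$ are at least
$$a+c-m(n-m)=a+m>0,$$
and Lemma \ref{l:weights} applies. \qed

\section{Passing to the Hilbert scheme} \label{s:Hilb}

In this section we split the Koszul complex on the cyclic locus, and deduce Theorem \ref{t:coeff}.

\ssec{The Koszul complex on the cyclic locus}

\sssec{} \label{sss:Hilb}

Let $\CZ\subset \CX^\cyc$ be the closed subscheme defined by $XY=YX$, and let $\CI$ be its ideal sheaf.

\medskip

A point of $\CZ$ with values in a ring $k'$ is the same as an ideal $J\subset k'[x,y]$ together with an isomorphism of $k'$-modules
$k'[x,y]/J\simeq V_{k'}$; the isomorphism is $a\mapsto a(X,Y)v$. In other words, $\CZ$ is the frame bundle of $\CV$. We have
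$$\CZ/G\simeq \Hilb,$$
and $\CO_\CZ\otimes W$ descends to $\CW$.

\medskip

We will use Fogarty's theorem \cite{Fo}: the scheme $\Hilb_\BZ$ is smooth over $\BZ$, with geometrically irreducible fibers of dimension $2n$.
In particular, $\CZ$ is smooth.

\sssec{}

Identify $\fg^*$ with $\fg$ by the trace form. Over $\CZ$ we have the $G$-equivariant map of vector bundles
\begin{equation} \label{e:apply}
\CO_\CZ\otimes \fg\to \CO_\CZ\otimes V, \quad \xi\mapsto \xi v.
\end{equation}

The differential of $K_\CX$ vanishes modulo $\CI$. Hence, reduction modulo $\CI$, followed by the exterior algebra of \eqref{e:apply},
is a $G$-equivariant map of sheaves of commutative DG algebras
$$\varphi:K_\CX|_{\CX^\cyc}\to \CO_\CZ\otimes \Lambda^\bullet(\fg)\to \bigoplus_j\, \CO_\CZ\otimes \Lambda^j(V)[j],$$
where the last two algebras have zero differential.

\medskip

Let $\CF\subset \CO_\CZ\otimes \fg$ be the subsheaf of matrices that commute with $X$ and $Y$. We claim:

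\begin{prop} \label{p:split} \hfill

\smallskip

\noindent{\em(a)} The subsheaf $\CF$ is a subbundle, and reduction modulo $\CI$ identifies the homology sheaf $\CH_j(K_\CX|_{\CX^\cyc})$
with $\Lambda^j\CF\subset \CO_\CZ\otimes \Lambda^j(\fg)$.

\smallskip

\noindent{\em(b)} The map $\varphi$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
The differential of $K_\CX$ sends $\xi\in \fg$ to the function $\on{tr}(\xi[X,Y])$, whose de Rham differential is
$$\on{tr}([Y,\xi]\,dX)+\on{tr}([\xi,X]\,dY).$$
Since $\CZ$ is smooth, $\CI/\CI^2$ is a subbundle of $\Omega^1_\CX|_\CZ$. Hence, $\CF$ is the kernel of the surjection of vector bundles
$\CO_\CZ\otimes \fg\to \CI/\CI^2$. In particular, it is a subbundle.

\medskip

Away from $\CZ$ the complex $K_\CX|_{\CX^\cyc}$ is acyclic. Near a point of $\CZ$, choose a basis of $\CO\otimes \fg$, whose first members map to a regular
sequence generating $\CI$. Subtracting from the other members suitable combinations of these, we can arrange that they map to zero.
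Their restrictions to $\CZ$ then form a basis of $\CF$. In this basis, $K_\CX$ is the tensor product of a resolution of $\CO_\CZ$ and the exterior
algebra on the latter members, with zero differential. This proves (a).

\medskip

In the notation of Sect. \ref{sss:Hilb}, a section of $\CF$ is an endomorphism of the $k'[x,y]$-module $k'[x,y]/J$. Evaluation at $1$ identifies
such endomorphisms with elements of this module. So \eqref{e:apply} restricts to an isomorphism $\CF\to \CO_\CZ\otimes V$, and (b) follows from (a).
\end{proof}

\ssec{Proof of Theorem \ref{t:coeff}}

\sssec{}

Let $W$ be any finite-dimensional polynomial representation. Combining Corollary \ref{c:cyc} with Proposition \ref{p:split}(b), we obtain an isomorphism
\begin{equation} \label{e:Phi}
\Phi_W:\RG(G,K\otimes k[V]\otimes W)\overset{\sim}\longrightarrow \bigoplus_{j=0}^n\, \RG(\Hilb,\Lambda^j\CV\otimes \CW)[j].
\end{equation}

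Suppose that $W$ has a good filtration. By Proposition \ref{p:conn}, the left-hand side has no cohomology in positive degrees. The
same is then true for the summand with $j=0$ on the right. This is point (a) of the theorem.

\sssec{}

By Theorem \ref{t:good}, point (a) applies also to $\Lambda^j(V)\otimes W$. Hence, the $j$-th homology of the right-hand side of \eqref{e:Phi}
is $H^0(\Hilb,\Lambda^j\CV\otimes \CW)$.

\medskip

The center of $G$ acts on $K\otimes \Sym^{e'}(V^*)\otimes W$ with weight $e-e'$. So on the left-hand side of \eqref{e:Phi} only the
summand $\Sym^e(V^*)\subset k[V]$ contributes. This gives point (b). \qed

\section{The Harish-Chandra homomorphism} \label{s:HC}

For $W$ trivial, Theorem \ref{t:coeff} identifies $H_j(R_k)$ with the space of sections of $\Lambda^j\CV$.
In this section we show that $\HC_k$ evaluates these sections at $n$ distinct points, determine its image, and then
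pass from fields to $\BZ$.

\ssec{The target} \label{ss:target}

\sssec{}

Let $A=\BZ[x,y]$, and write $z_i=(x_i,y_i)$. We have $B=(A\oplus A\theta)^{\otimes n}$. This algebra has a basis of tensor products of monomials, which $S_n$
permutes up to sign. Call a basis element \emph{bad} if two of its tensor factors are equal to the same odd monomial $x^ay^b\theta$.

\medskip

A bad element is sent to its negative by a transposition. Any other basis element is fixed by the stabilizer of the line that it spans.
Considering one orbit at a time, we obtain the following.

\begin{lem} \label{l:target} \hfill

\smallskip

\noindent{\em(a)} The signed orbit sums of the basis elements that are not bad form a $\BZ$-basis of $B^{S_n}$. The part of $B^{S_n}$ of homological degree $j$ is
isomorphic to $\Gamma^{n-j}(A)\otimes \Lambda^j(A)$.

\smallskip

\noindent{\em(b)} For any ring $k$, the map $B^{S_n}\otimes k\to (B_k)^{S_n}$ is injective. Its image consists of the invariants in which no bad element occurs.
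Its cokernel is a direct sum of copies of the $2$-torsion of $k$, one for each orbit of bad elements.
\end{lem}

\sssec{} \label{sss:power sums}

For $a\in A\oplus A\theta$, let $a^{(i)}\in B$ be the element $a$ placed in the $i$-th factor, and set $\sigma(a)=\sum_i a^{(i)}$.
We recall that these elements generate $B^{S_n}\otimes \BQ$ as an algebra.

\medskip

Indeed, this algebra is spanned by the sums $\sum a_1^{(i_1)}\cdots a_s^{(i_s)}$, taken over pairwise distinct indices. Such a sum differs
from $\sigma(a_1)\cdots \sigma(a_s)$ by a combination of sums of the same kind with smaller $s$.

\ssec{The case of a field} \label{ss:field}

\sssec{}

Let $k$ be an algebraically closed field. We will prove:

\begin{prop} \label{p:field}
The map $\HC_k$ is injective, and no bad element occurs in its image. If $k$ has characteristic $0$, it is bijective.
\end{prop}

\sssec{Step 1}

Let $U\subset (\BA^2)^n$ be the open subset of tuples $(z_1,\dots,z_n)$ of pairwise distinct points. Define
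$$\iota:U\to \CZ, \quad (z_1,\dots,z_n)\mapsto \left(\on{diag}(x_i),\,\on{diag}(y_i),\,e_1+\dots+e_n\right),$$
where $e_1,\dots,e_n$ is the basis of $V$. Pulling back along $\iota$, and writing $\theta_i$ for $e_i$, we obtain a homomorphism of algebras
$$\ev:H^0(\Hilb,\Lambda^\bullet\CV)\to \CO(U)\otimes \Lambda[\theta_1,\dots,\theta_n].$$

The map $U\to \Hilb$ is quasi-finite, and $\Hilb$ is integral of dimension $2n=\dim(U)$. Hence, this map is dominant, and $\ev$ is injective.

\sssec{Step 2}

Let $\Phi$ be the isomorphism \eqref{e:Phi} for $W$ trivial. We claim that for $\alpha\in H_j(R_k)$,
\begin{equation} \label{e:compat}
\HC_k(\alpha)|_U=\ev(\Phi(\alpha)).
\end{equation}

Let $\gamma\in K$ be a cycle representing the image of $\alpha$ in $H_j(K)$. The pullback of the section $\Phi(\alpha)$ to $\CZ$ is $\varphi(\gamma)$.
By Proposition \ref{p:split}(a), $\iota^*\gamma$ is a section of $\Lambda^j(\iota^*\CF)$. Since the $z_i$ are distinct, $\iota^*\CF$ is
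the bundle of diagonal matrices. Therefore, $\iota^*\gamma$ involves only the variables $\theta_{ii}$.

\medskip

The map $K\to B$ sends $\theta_{ii}$ to $\theta_i$. The map \eqref{e:apply} sends it to $e_i$, the image of $e_1+\dots+e_n$ under the $i$-th diagonal matrix unit.
This proves \eqref{e:compat}. Together with Step 1, it shows that $\HC_k$ is injective.

\sssec{Step 3}

Let $a\in k[x,y]$. The trace of multiplication by $a$ on $\CV$ is a function on $\Hilb$, which $\ev$ sends to $\sigma(a)$. The class of $a$ is a
section of $\CV$, which $\ev$ sends to $\sigma(a\theta)$. By \eqref{e:compat} and Sect. \ref{sss:power sums}, $\HC_k$ is surjective in characteristic $0$.

\sssec{Step 4}

It remains to exclude bad elements. By Lemma \ref{l:target}(b), we can assume that $k$ has characteristic $2$; we can also assume that $j\geq 2$.
Let $f(z_1,\dots,z_n)$ be the coefficient of $\theta_1\cdots\theta_j$ in $\HC_k(\alpha)$.

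\medskip

We first show that $f$ vanishes on the locus $z_1=z_2$. Let $T$ be the affine space of tuples $(x_1,\dots,x_n,h)$, where $h$ is a polynomial in one
variable of degree $<n$. The ideal
$$\left((x-x_1)\cdots(x-x_n),\ y-h(x)\right)$$
defines a map $T\to \Hilb$, along which $\CV$ pulls back to the free sheaf with basis $1,x,\dots,x^{n-1}$. On the dense open subset where the $x_i$ are distinct,
this map factors through $U$ via $z_i=(x_i,h(x_i))$, and $x^r$ becomes $\sum_i x_i^r\theta_i$. Hence, by \eqref{e:compat}, the polynomial
$$f\left((x_1,h(x_1)),\dots,(x_n,h(x_n))\right)\in \CO(T)$$
is an $\CO(T)$-linear combination of the minors $\det(x_a^{r_b})_{1\leq a,b\leq j}$. So it vanishes when $x_1=x_2$. By Lagrange interpolation, the
resulting tuples $(z_1,\dots,z_n)$ are dense in the locus $z_1=z_2$. This proves the claimed vanishing.

\medskip

Now write
$$f=\sum_{\mu,\nu} \mu(z_1)\,\nu(z_2)\, f_{\mu,\nu}(z_3,\dots,z_n),$$
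where $\mu$ and $\nu$ run over monomials. We have $f_{\mu,\nu}=f_{\nu,\mu}$ by invariance. Setting $z_1=z_2=z$, we get
$\sum_\mu \mu(z)^2 f_{\mu,\mu}=0$, and hence $f_{\mu,\mu}=0$ for all $\mu$.

\medskip

Every orbit of bad elements of degree $j$ contains one whose odd factors are the first $j$, with the first two equal. By the above, its coefficient in
$\HC_k(\alpha)$ is zero. \qed

\ssec{Proof of Theorem \ref{t:main}}

By flat base change, Proposition \ref{p:field} holds also for $k=\BQ$ and $k=\BF_p$.

\sssec{Point (a)}

Grade $K$ and $B$ by giving the $x$'s and $y$'s degree $1$ and the $\theta$'s degree $2$. Fix a degree. For $j\in \BZ$, let $M_j$ be the corresponding
component of $H_j(R_\BZ)$, and let $L_j$ be the corresponding component of $B^{S_n}$ in homological degree $j$. The latter is free of some finite rank $r_j$.

\medskip

The map $M_j\to L_j$ is bijective after tensoring with $\BQ$. Hence, its kernel is the torsion subgroup $M_j^{\on{tor}}$, its image is free of rank $r_j$, and
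$$M_j\simeq \BZ^{r_j}\oplus M_j^{\on{tor}}.$$

By the universal coefficient theorem, the corresponding component of $H_j(R_{\BF_p})$ has dimension
$$r_j+\dim\left(M_j^{\on{tor}}/p\right)+\dim\left(M_{j-1}^{\on{tor}}[p]\right).$$
By Proposition \ref{p:field} and Lemma \ref{l:target}(b), this component embeds into $L_j/p$, so its dimension is at most $r_j$. Therefore,
$M_{j-1}^{\on{tor}}[p]=0$ for all $j$ and $p$, i.e., all $M_j$ are torsion-free.

\medskip

Thus, $M_j$ is a subgroup of finite index in $L_j$, and $M_j/p\to L_j/p$ is injective for every prime $p$. It follows that $M_j=L_j$.

\sssec{Point (b)}

The map $\varphi$ is defined over $\BZ$. It gives rise to a map of $E_\infty$-algebras
$$\Phi_\BZ:R_\BZ\to \RG\Big(\Hilb_\BZ,\bigoplus_j \Lambda^j\CV[j]\Big).$$
All the schemes involved are flat over $\BZ$, so $\Phi_\BZ$ commutes with derived base change. By \eqref{e:Phi}, its cone becomes zero
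after derived base change to $\BQ$ and to every $\BF_p$. Hence, the cone is zero.

\medskip

For $i>0$, the group $H^i(\Hilb_\BZ,\Lambda^j\CV)$ is torsion by Theorem \ref{t:coeff}(a). It is also a direct summand of $H_{j-i}(R_\BZ)$, which is torsion-free by
point (a). So it vanishes. Therefore, the tautological map of $E_\infty$-algebras
$$\bigoplus_j H^0(\Hilb_\BZ,\Lambda^j\CV)[j]\to \RG\Big(\Hilb_\BZ,\bigoplus_j \Lambda^j\CV[j]\Big)$$
is an equivalence.

\medskip

Thus, $R_\BZ$ is equivalent to a graded-commutative ring with zero differential. This ring is $H_\bullet(R_\BZ)\simeq B^{S_n}$, which is free over $\BZ$.
Point (b) follows by tensoring with $k$ and using Lemma \ref{l:target}(a).

\sssec{Point (c)}

Since $H_\bullet(R_\BZ)$ is free, we have $H_\bullet(R_k)=H_\bullet(R_\BZ)\otimes k$. By point (a), $\HC_k$ identifies with the map $B^{S_n}\otimes k\to (B_k)^{S_n}$.
We conclude by Lemma \ref{l:target}(b), since bad elements exist whenever $n\geq 2$. \qed

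\ssec{Proof of Corollary \ref{c:torus}}

\sssec{}

The unit section of $G$ is cut out by the regular sequence of the entries of $g-1$. Hence, the derived fiber of the commutator map is given by the
Koszul complex of the entries of
$$XYX^{-1}Y^{-1}-1=(XY-YX)\,X^{-1}Y^{-1}.$$
Right multiplication by $X^{-1}Y^{-1}$ is a $G$-equivariant automorphism of the trivial bundle with fiber $\fg$ over $G\times G$. So this Koszul complex is
isomorphic, as an equivariant DG algebra, to $K[\delta^{-1}]$, where $\delta=\det(X)\det(Y)$.

\sssec{}

Since $\delta$ is invariant, inverting it commutes with the formation of the Hochschild complex. We obtain
$$\RG(\on{LocSys}_G(T^2)_k,\CO)\simeq R_k[\delta^{-1}].$$
The equivalence of Theorem \ref{t:main}(b) induces $\HC_k$ on homology, so it sends $\delta$ to $\prod_i x_iy_i$. Inverting this element commutes with
taking $S_n$-invariants, and the corollary follows. \qed

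\begin{thebibliography}{BFPRW}

\bibitem[ABW]{ABW} K.~Akin, D.~Buchsbaum and J.~Weyman, {\it Schur functors and Schur complexes}, Adv. Math. {\bf 44} (1982).

\bibitem[BFPRW]{BFPRW} Yu.~Berest, G.~Felder, S.~Patotski, A.~Ramadoss and T.~Willwacher,
{\it Representation homology, Lie algebra cohomology and the derived Harish-Chandra homomorphism},
J. Eur. Math. Soc. {\bf 19} (2017), 2811--2893.

\bibitem[BRY]{BRY} Yu.~Berest, A.~Ramadoss and W.-K.~Yeung, {\it Representation homology of topological spaces},
Int. Math. Res. Not. (2022).

\bibitem[Do]{Do} M.~Domokos, {\it Vector invariants of a class of pseudoreflection groups and multisymmetric syzygies},
J. Lie Theory {\bf 19} (2009), 507--525.

\bibitem[FS]{FS} L.~Fargues and P.~Scholze, {\it Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Fo]{Fo} J.~Fogarty, {\it Algebraic families on an algebraic surface}, Amer. J. Math. {\bf 90} (1968).

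\bibitem[GKRV]{GKRV} D.~Gaitsgory, D.~Kazhdan, N.~Rozenblyum and Y.~Varshavsky,
{\it A toy model for the Drinfeld--Lafforgue shtuka construction}, Indag. Math. {\bf 33} (2022).

\bibitem[GG]{GG} W.~L.~Gan and V.~Ginzburg, {\it Almost-commuting variety, D-modules, and Cherednik algebras},
Int. Math. Res. Pap. (2006).

\bibitem[Ha]{Ha} M.~Haiman, {\it Vanishing theorems and character formulas for the Hilbert scheme of points in the plane},
Invent. Math. {\bf 149} (2002).

\bibitem[HL]{HL} D.~Halpern-Leistner, {\it The derived category of a GIT quotient}, J. Amer. Math. Soc. {\bf 28} (2015).

\bibitem[Ja]{Ja} J.~C.~Jantzen, {\it Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[LNY]{LNY} P.~Li, D.~Nadler and Z.~Yun, {\it Functions on the commuting stack via Langlands duality}, arXiv:2301.02618.

\bibitem[Sc]{Sc} L.~Scala, {\it Cohomology of the Hilbert scheme of points on a surface with values in representations of tautological bundles},
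Duke Math. J. {\bf 150} (2009).

\bibitem[SY]{SY} J.~Sempliner and X.~Yang, {\it On the normality of the commuting scheme}, arXiv:2609.27360.

\bibitem[SXY]{SXY} A.~Sheshmani, X.~Xia and B.~Yuan, {\it On the normality of commuting scheme for general linear Lie algebra}, arXiv:2505.13013.

\bibitem[Te]{Te} C.~Teleman, {\it The quantization conjecture revisited}, Ann. of Math. {\bf 152} (2000).

\bibitem[Va]{Va} F.~Vaccarino, {\it Linear representations, symmetric products and the commuting scheme}, J. Algebra {\bf 317} (2007).

\bibitem[VdB]{VdB} M.~Van den Bergh, {\it Cohen--Macaulayness of modules of covariants}, Invent. Math. {\bf 106} (1991).

\bibitem[Xi]{Xi} X.~Xia, {\it A higher-dimensional Chevalley restriction theorem for classical groups in characteristic $p$}, arXiv:2403.08665.

\end{thebibliography}

\end{document}
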